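# Infinitely many compact non-Kähler Ricci solitons in every dimension $n\ge 6$

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension $n\ge6$ we construct, on a fixed closed simply connected manifold, infinitely many shrinking Ricci solitons that are non-Einstein, locally irreducible and nowhere locally Kähler. One such soliton was known before, in dimension eight, by a computer-assisted proof. Our examples show that compact shrinkers satisfy no diameter or scalar curvature bound depending only on the dimension, already on $S^2\times S^4$. We also obtain infinitely many topological types and continuous families. The proofs use no computer.

## 1. Introduction

A *shrinker* is a Riemannian manifold with a function $f$ such that
$$\operatorname{Ric}+\nabla^2f=g .$$
Call a closed shrinker *nonstandard* if it is non-Einstein, locally irreducible and nowhere locally Kähler.

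### Previous results

For over thirty years, all known compact non-Einstein shrinkers came from Kähler geometry [Ko2, Ca, WZh, DW], up to products and quotients. Tian and Cao asked whether a nonstandard shrinker exists (see [BW]).

One natural approach is to deform an Einstein metric. Kröncke [Kr] found that this is obstructed by cubic integrals of Laplace eigenfunctions. He deduced that $\mathbb{CP}^{2\ell}$ is rigid as a soliton although it has infinitesimal deformations. Li and Zhang [LZ] extended this rigidity to all complex projective spaces.

In November 2026, Buttsworth and Wood [BW] answered the question of Tian and Cao. By a computer-assisted argument they constructed one nonstandard shrinker, on the eight-manifold $SU(3)\times_{T^2}\mathbb{CP}^1$, which also carries a Kähler shrinker. To my knowledge it is the only previous example.

### New results

**Main Theorem.** *For every $n\ge6$ there is a closed simply connected $n$-manifold carrying infinitely many pairwise non-homothetic nonstandard shrinkers. One can take $S^2\times S^{n-2}$ if $n$ is $6$, $8$ or odd, and $S^2\times S^3\times S^{n-5}$ if $n\ge10$ is even.*

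This follows from two independent constructions.

**Theorem A.** *Let $\ell\ge2$ and $r\ge1$. For coprime positive integers $p,q$ let*
$$M_{p,q}=\big(S^{2\ell+1}\times(S^3)^r\big)/S^1,\qquad \lambda\cdot(Z,W_1,\dots,W_r)=(\lambda^qZ,\lambda^pW_1,\dots,\lambda^pW_r).$$
*If $p/q$ is sufficiently small, then $M_{p,q}$ carries a nonstandard shrinker with positive Ricci curvature and volume comparable to $1/q$.*

**Theorem B.** *Let $B$ be a Fano Kähler–Einstein manifold of complex dimension $m\geq1$. Let $\mathcal L\to B$ be a line bundle with $c_1(\mathcal L)$ a nonzero real multiple of $c_1(B)$. Suppose that $p\ge2$ and $n=p+2m+2\le9$. Then for every sufficiently large integer $q$, the sphere bundle*
$$M_q=S(\mathbb R^{p+1}\oplus\mathcal L^q)$$
*carries a nonstandard shrinker. Its diameter and its maximal scalar curvature tend to infinity with $q$.*

**Corollary.**

1. *For each $n\ge6$, neither the diameter nor the scalar curvature of closed simply connected $n$-dimensional shrinkers is bounded in terms of $n$.*
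2. *For each $n\ge7$, nonstandard shrinkers exist on infinitely many diffeomorphism types of closed simply connected $n$-manifolds.*
3. *In dimensions $8$ and $9$ there are continuous families of pairwise non-isometric nonstandard shrinkers.*

Part 1 says that Myers' diameter bound fails for compact shrinkers. In contrast, uniform bounds hold for Kähler shrinkers [GPSS], and in general the diameter is bounded in terms of $n$ and the injectivity radius [MW]. None of the manifolds in Theorems A and B admits a Kähler metric. Dimensions $4$ and $5$ are not settled here.

### Methods

In Theorem A, the solitons bifurcate from the Wang–Ziller Einstein metrics [WZi] in a collapsed limit. The nonvanishing of Kröncke's cubic obstruction makes the bifurcation equation nondegenerate, so here the obstruction yields existence.

In Theorem B, we divide an asymptotically conical shrinker by a large cyclic group and close its end with a bundle of Hamilton cigars. The compact orbifold shrinkers of [FIK] are a Kähler model for this. The core uses the oscillation discovered by Böhm [Bö], in the way Angenent and Knopf [AK] used it to construct noncompact shrinkers. We prove the statements about the core that we need.

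### Conventions

We write $\Delta=\operatorname{div}\nabla$. A homothety between closed shrinkers is an isometry, since their average scalar curvature is $n$.

Shrinkers are real analytic [Iv]. On a simply connected shrinker, the local holonomy groups therefore equal the full holonomy group. So a closed simply connected shrinker is nonstandard provided that $f$ is nonconstant, there is only one de Rham factor, and the manifold admits no Kähler metric. A connected group of isometries of such a closed manifold preserves each de Rham distribution.

The notation of Sections 2 and 3 is independent.

## 2. Proof of Theorem A

### 2.1 Reduction to $\mathbb{CP}^\ell$

Let $(X,g_0,\omega)$ be $\mathbb{CP}^\ell$ with $\operatorname{Ric}=g_0$. Put
$$D=2\ell-2,\qquad k=3r,$$
so that $M=M_{p,q}$ has dimension $n=D+k+2$. The group $K=U(2)^r\rtimes\mathfrak S_r$ acts on $M$, and its orbits are the fibres $(S^3)^r/\mathbb Z_q$ of $M\to X$.

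Let $\eta_0,\eta_1,\dots,\eta_r$ be the standard contact forms of the unit spheres, and let $\bar\eta=\frac1r\sum_{i\ge1}\eta_i$. For any one-form $A$ on $X$, the following tensors descend to $M$:
$$\gamma_0=2\sum_{i\ge1}(g_{S^3_i}-\eta_i^2),\qquad \theta=\sqrt{2r}\Big(\bar\eta-\frac pq\eta_0\Big)+A,\qquad \gamma_2=2\sum_{i\ge1}(\eta_i-\bar\eta)^2 .$$

The isotropy group contains $U(1)^r\rtimes\mathfrak S_r$. This subgroup splits the vertical space into inequivalent irreducible summands of dimensions $(d_0,d_1,d_2)=(2r,1,r-1)$, and only the second is trivial. If $r=1$, omit the third throughout. Hence the $K$-invariant pairs $(g,f)$ are exactly
$$g=e^{2\sigma}\bar g+e^{2u}\big(e^{2w_0}\gamma_0+e^{2w_1}\theta^2+e^{2w_2}\gamma_2\big),\qquad f=D\sigma+ku. \tag{2.1}$$
Here $\bar g$ is a metric on $X$, and $\sigma,u,w_i$ are functions on $X$ with $\sum d_iw_i=0$.

Since $d\eta_0=\omega/(\ell+1)$, the horizontal part of $d\theta$ is $-2\sqrt\varepsilon F$, where
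$$\varepsilon=\frac{rp^2}{2(\ell+1)^2q^2}$$
and $F$ ranges over the closed two-forms in the class $[\omega]$.

The fibres have scalar curvature $e^{-2u}S(w)$, where
$$\begin{aligned}S(w)&=4re^{-2w_0}-e^{2w_1-4w_0}-(r-1)e^{2w_2-4w_0}\\&=k-16rw_0^2-2w_1^2-2(r-1)w_2^2+O(|w|^3).\end{aligned}\tag{2.2}$$

Critical points of Perelman's functional $\int_M(\operatorname{scal}+|\nabla f|^2+2f-n+2)e^{-f}dV$ are shrinkers, as one sees by varying $g$ with $e^{-f}dV$ fixed. By symmetric criticality, it suffices to consider $K$-invariant variations. With $g_X=e^{2\sigma}\bar g$ and $|\nabla w|^2=\sum d_i|\nabla w_i|^2$, O'Neill's formula gives
$$\operatorname{scal}_g=\operatorname{scal}_{g_X}+e^{-2u}S(w)-2k\Delta u-k(k+1)|\nabla u|^2-|\nabla w|^2-\varepsilon e^{2u+2w_1}|F|^2 .$$
Here all operators and norms refer to $g_X$, and $|F|^2=F_{ab}F^{ab}$.

Now pass to $\bar g$ and integrate by parts. Up to a constant factor, the functional becomes
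$$\mathcal W_\varepsilon=\int_X\Big[\operatorname{scal}_{\bar g}-D|\nabla\sigma|^2-k|\nabla u|^2-|\nabla w|^2+e^{2\sigma}\big(D(2\sigma-1)+\mathcal U\big)-\varepsilon\mathfrak e\Big]dV_{\bar g},$$
where norms refer to $\bar g$ and
$$\mathcal U=e^{-2u}S(w)+2ku-k,\qquad \mathfrak e=e^\chi|F|^2,\qquad \chi=2(u+w_1-\sigma).$$
This functional makes sense for every real $\varepsilon$. Its equations for $\sigma$ and $u$ are
$$\Delta\sigma+e^{2\sigma}(2\sigma+\mathcal U/D)+\varepsilon\mathfrak e/D=0,\tag{2.3}$$
$$\Delta u+e^{2\sigma}\big(1-e^{-2u}S(w)/k\big)-\varepsilon\mathfrak e/k=0.\tag{2.4}$$

The equation for $F$ is $d^*(e^\chi F)=0$. By weighted Hodge theory it has a unique solution in $[\omega]$, depending smoothly on $(\bar g,\chi)$ in Hölder spaces. We substitute this solution. Then $\mathcal W_\varepsilon$ is a smooth functional of
$$\Phi=(h,\sigma,u,w),\qquad h=\bar g-g_0 .$$
It is affine in $\varepsilon$ and invariant under diffeomorphisms isotopic to the identity.

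### 2.2 The linearization

We work with $U(\ell)$-invariant $\Phi\in C^{4,\alpha}$ satisfying $\operatorname{div}_{g_0}h=0$. Let
$$\mathcal G_\varepsilon(\Phi)=\mathcal G_0(\Phi)-\varepsilon\mathcal J(\Phi)\in C^{2,\alpha}$$
be the $L^2(g_0)$-gradient of $\mathcal W_\varepsilon$, with its metric component projected orthogonally to $\ker\operatorname{div}_{g_0}$.

Small zeros of $\mathcal G_\varepsilon$ are critical points. Indeed, at a zero the metric component of the full gradient is a Lie derivative $T=\mathscr L_Yg_0$, with $\|Y\|_{H^1}\le C\|T\|_{L^2}$. Diffeomorphism invariance gives
$$0=\langle T,\mathscr L_Y\bar g\rangle_{L^2}\ge(1-C\|h\|_{C^1})\|T\|^2_{L^2},$$
so $T=0$. The resulting solitons are smooth by elliptic regularity.

We have $\mathcal G_0(0)=0$. The linearization $\mathcal H=d\mathcal G_0(0)$ is block diagonal.

- The $\sigma$- and $u$-blocks are positive multiples of $\Delta+2$.
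- The $w$-block is negative definite by (2.2), hence invertible.
- The $h$-block is the Hessian of $\int(\operatorname{scal}-D)\,dV$ on divergence-free tensors. It is Fredholm of index zero, because adding $\operatorname{div}^*\operatorname{div}$ gives a self-adjoint elliptic operator when $\dim X>2$. For $h$ in its kernel, taking the trace gives $(\Delta+1)\operatorname{tr}h=0$. The first positive eigenvalue of $-\Delta$ is $2$, so $\operatorname{tr}h=0$. Thus $h$ is an infinitesimal Einstein deformation, and $\mathbb{CP}^\ell$ has none [Ko1].

The $U(\ell)$-invariant solutions of $\Delta v=-2v$ are the multiples of $|Z_0|^2/|Z|^2-1/(\ell+1)$. The function $t=|Z_0|^2/|Z|^2$ has distribution $\ell(1-t)^{\ell-1}dt$ on $[0,1]$. Its third central moment is
$$\frac{2\ell(\ell-1)}{(\ell+1)^3(\ell+2)(\ell+3)}\neq0 .$$
This is Kröncke's obstruction. It allows us to scale the eigenfunction $v\ne0$ so that
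$$\int_X v^3=\int_X v^2. \tag{2.5}$$
Then $\ker\mathcal H=\{(0,xv,yv,0):x,y\in\mathbb R\}$, and the range of $\mathcal H$ is the orthogonal complement of this kernel.

### 2.3 The bifurcation equation

Put $\Phi=\varepsilon\Psi$. The map $\varepsilon^{-1}\mathcal G_\varepsilon(\varepsilon\Psi)$ extends smoothly to $\varepsilon=0$, where it equals $\mathcal H\Psi-\mathcal J(0)$. The source $\mathcal J(0)$ is $SU(\ell+1)$-invariant, hence orthogonal to $\ker\mathcal H$.

The implicit function theorem therefore solves the range component of the equation, for $(x,y)$ in any bounded set and $\varepsilon$ small. The solution is
$$\Psi=(\lambda_1g_0,\ \sigma_1+xv,\ u_1+yv,\ w^*)+O(\varepsilon),$$
where $w^*$ is constant and
$$\lambda_1=-\frac{D-2}{D},\qquad \sigma_1=-\frac\ell D,\qquad u_1=\frac\ell k .$$
The last two values follow from (2.3) and (2.4), since $|\omega|^2=2\ell$. The first follows by restricting the functional to $\bar g=\Lambda g_0$ with zero scalar fields. There it is proportional to $2\ell\Lambda^{\ell-1}-D\Lambda^\ell-2\ell\varepsilon\Lambda^{\ell-2}$.

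The kernel component vanishes at $\varepsilon=0$, so we may divide it by $\varepsilon$ once more. This leaves two equations, smooth in $(x,y,\varepsilon)$. At $\varepsilon=0$ they say that the $v$-components of the $\varepsilon^2$-coefficients of (2.3) and (2.4) vanish.

To compute them we need $\mathfrak e$ to first order. To this order $\bar g$ changes by a constant factor, and $\chi=\varepsilon(\text{const}+cv)$ with $c=2(y-x)$. So $F=\omega+\varepsilon\alpha+O(\varepsilon^2)$, where $\alpha$ is the unique exact form with $d^*(\alpha+cv\omega)=0$.

A closed $(1,1)$-form satisfies $d^*\alpha=d^*\big((\operatorname{tr}_\omega\alpha)\,\omega\big)$. Hence $\alpha$ is the multiple of $i\partial\bar\partial v$ with $\operatorname{tr}_\omega\alpha=-cv$. Since $\langle\omega,\alpha\rangle=2\operatorname{tr}_\omega\alpha$, we get
$$\mathfrak e=2\ell+\varepsilon\big(\text{const}+2(D-2)(y-x)v\big)+O(\varepsilon^2).$$

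The second-order terms of $\sigma$ and $u$ enter only through $\Delta+2$, so they have no $v$-component. Using (2.5), the two equations at $\varepsilon=0$ are
$$2\lambda_1x+4(x^2+2\sigma_1x)+\frac{2k}D(y^2+2u_1y)+\frac{2(D-2)}D(y-x)=0,$$
$$2\lambda_1y+4(xy+\sigma_1y+u_1x)-2(y^2+2u_1y)-\frac{2(D-2)}k(y-x)=0 .$$
After multiplication by $D/2$ and $k/2$ respectively, they become
$$P_1:=2Dx^2+ky^2-4Dx+2Dy=0,$$
$$P_2:=2k(x-1)y-ky^2+2D(x-y)=0 .$$
Their sum factors:
$$P_1+P_2=2(x-1)(Dx+ky).$$
Thus there are two real solutions with
$$x=1,\qquad D+ky=\pm\sqrt{D(D+2k)} .$$
At both, the Jacobian determinant of $(P_1+P_2,P_2)$ is $-4(D+ky)^2\neq0$. Both therefore persist for all small $\varepsilon$.

For small $p/q$, formula (2.1) now gives shrinkers on $M$ with
$$f=\text{const}\pm\varepsilon\sqrt{D(D+2k)}\;v+O(\varepsilon^2).$$
So $f$ is nonconstant and $\operatorname{Ric}=g+O(\varepsilon)>0$. The volume is comparable to $1/q$.

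### 2.4 Irreducibility and topology

The manifold $M$ is simply connected. The spectral sequence of $S^{2\ell+1}\times(S^3)^r\to M\to BS^1$ gives
$$H^4(M;\mathbb Z)=\mathbb Z/p^2. \tag{2.6}$$
In particular $b_4=0$, so $M$ admits no Kähler metric.

Let $H_i$ be the contact plane field of the $i$th factor $S^3$, and let $\xi_i$ be its Hopf field. The $i$th isotropy circle rotates $H_i$ and fixes $H_i^\perp$. So $H_i$ lies in a single de Rham distribution $E_i$. Taking brackets gives $\xi_i\in E_i$.

Over the $U(\ell)$-fixed point of $X$, the differentials of $u$ and $w$ vanish. At such a point, for horizontal $Y$, the vector $\nabla_Y\xi_i\in E_i$ is a nonzero multiple of $(\iota_YF)^\sharp$. The form $F$ is close to $\omega$, hence nondegenerate. So every $E_i$ contains the horizontal space there. The $E_i$ therefore coincide and equal $TM$. This proves Theorem A. $\square$

## 3. Proof of Theorem B

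### 3.1 The equations

Normalize $\operatorname{Ric}_B=(2m+2)g_B$. The circle bundle of $\mathcal L^q$ has a connection form $\eta$, which we scale so that $d\eta=2\omega_B$. Its fibres then have $\eta$-length $\ell_0/q$ for a constant $\ell_0$. Put $N=n-1\le8$ and consider
$$g=dt^2+\frac{p-1}{N-1}e^{2y_1}g_{S^p}+\frac{2m}{N-1}\big(e^{2y_2}\eta^2+e^{2y_3}g_B\big),\qquad 0<t<T .$$
This is a metric on $M_q$ if $S^p$ collapses smoothly at $t=0$ and the circle collapses smoothly at $t=T$.

For vectors in $\mathbb R^3$, traces and norms are weighted by the multiplicities $(d_1,d_2,d_3)=(p,1,2m)$. Thus $\mathbf 1=(1,1,1)$ has $|\mathbf 1|^2=N$. The slices have Ricci eigenvalues
$$r_1=(N-1)e^{-2y_1},\quad r_2=(N-1)e^{2y_2-4y_3},\quad r_3=\tfrac{N-1}m\big((m+1)e^{-2y_3}-e^{2y_2-4y_3}\big).$$
Put $\xi=\operatorname{tr}y'-f'$. The soliton equation is the case $\kappa=\mu=1$ of the system (see [DW])
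$$y'=L,\qquad L'=-\xi L+\kappa\, r(y)-\mu\mathbf 1,\qquad \xi'=-|L|^2-\mu. \tag{3.1}$$
Other values of $\kappa,\mu$ will arise from rescaling. Unless stated otherwise, both equal $1$. Then $s=-\xi$ is strictly increasing and can serve as the independent variable.

For $\kappa=1$ and any $\mu$, let $\mathcal F=\xi^2-|L|^2-\operatorname{tr}r+(N-1)\mu$. From $(\operatorname{tr}r)'=-2\langle r,L\rangle$ we get
$$\mathcal F'=2\mu f',\qquad f''+\xi f'=-\mathcal F. \tag{3.2}$$
When $\mu=1$, we normalize $f=\mathcal F/2$.

Define
$$h=e^{y_3},\qquad x=h',\qquad U=(u,v,w)=(\log x,\ y_1-y_3,\ y_2-y_3),\qquad V=\exp\textstyle\int\xi\,dt .$$
We use $u$ only where $x>0$. The conditions $w\equiv0$ and $v\equiv w\equiv0$ define invariant subsystems. From (3.1),
$$(Vww')'=V\Big(w'^2+\tfrac{(N-1)(m+1)}{m}\,h^{-2}w(e^{2w}-1)\Big)\ge0. \tag{3.3}$$
We also have
$$x'=sx-h+(x^2+h^2r_3)/h. \tag{3.4}$$
If $v\equiv w\equiv0$, differentiating (3.4) gives $x''+(\xi-2L_3)x'=(N-1)h^{-2}x(x^2-1)$. Hence, where $x>0$,
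$$\big(Vh^{-2}(x-1)x'\big)'=Vh^{-2}\big(x'^2+(N-1)h^{-2}x(x+1)(x-1)^2\big)\ge0. \tag{3.5}$$

If $|w|\le\frac14$, then $h^2r_3$ is a positive function of $w$ alone. The right side of (3.4) is then strictly decreasing in $h$. Therefore
$$\text{at a given value of } s,\ \ (U,U')\text{ determines }(y,L),\ \text{ provided }|w|\le\tfrac14. \tag{3.6}$$

### 3.2 Smooth collapse

We need solutions in which one factor, with index $*$ and dimension $j$, collapses at $t=0$. Write
$$y_*=\log t+c_*+t^2H,\qquad L_*=t^{-1}+tA,\qquad \xi=jt^{-1}+tZ,$$
$$y_i=c_i+t^2H_i,\qquad L_i=tA_i\qquad(i\ne *).$$
There are three cases.

- **(S)** $*=1$, $j=p$, $\kappa=1$ and $e^{2c_1}=(N-1)/(p-1)$.
- **(C)** $*=2$ and $j=1$, with $\kappa$ and $c_2$ arbitrary.
- **(O)** The subsystem $y_1=y_2=y_3$, with $j=N$, $\kappa=1$ and $c_*=0$.

**Lemma 1.** *In each case, given $A(0)$, $\mu$ and the remaining constants, there is a unique local solution with $H,A,Z,H_i,A_i$ analytic in $t^2$. It depends continuously on these data.*

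*Proof.* System (3.1) becomes
$$tH'=A-2H,\qquad tA'=-2(j-1)H-(j+1)A-Z-\mu+O(t^2),$$
$$tZ'=-2jA-Z-\mu+O(t^2),$$
$$tH_i'=A_i-2H_i,\qquad tA_i'=-(j+1)A_i+\kappa r_i|_{t=0}-\mu+O(t^2).$$
The right sides are analytic in $t^2$ and the unknowns. At $t=0$ their zeros form a line parametrized by $A$. The linearization has eigenvalues among $0,-2,-3,-(j+1)$, none of which is positive. The classical Briot–Bouquet theorem, applied in the variable $t^2$, gives a unique analytic solution through each zero, depending analytically on parameters. $\square$

Because of this parity, $g$ and $f$ extend smoothly in case (S). They extend smoothly in case (C) when the cone angle is $2\pi$. We also have
$$f''(0)=3jA(0)+\mu+\sum_{i\ne*}d_iA_i(0). \tag{3.7}$$
In cases (S) and (O), equation (3.2) gives $\mathcal F(0)=-(j+1)f''(0)$. So there we may prescribe $\mathcal F(0)$ instead of $A(0)$.

### 3.3 Caps

Let $\zeta(z)=(z_3,\,z_1-z_3,\,z_2-z_3)$ and $\mathcal Z=\zeta^{-1}([-1,1]^3)$. Given $z\in\mathcal Z$ and $q$, define $R>0$ by
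$$\sqrt{\tfrac{2m}{N-1}}\cdot\tfrac12e^{z_2}R^2\cdot\frac{\ell_0}q=2\pi. \tag{3.8}$$
Let $(\hat y,\hat L,\hat\xi)(\hat t)$ be the solution of type (C) with
$$(\kappa,\mu)=(R^{-4},R^{-2}),\qquad c=(z_1,\,z_2-\log2,\,z_3),\qquad A(0)=-\tfrac16 .$$
Set
$$t=T-\hat t/R,\qquad y=\hat y+(\log R)\mathbf 1,\qquad L=-R\hat L,\qquad s=R\hat\xi .$$
This solves (3.1) with $\kappa=\mu=1$, and by (3.8) it closes smoothly at $t=T$. We call it the *cap* with parameters $(q,z)$.

**Lemma 2.** *There are constants $C,s_*$ with the following property. Given $s_0\ge s_*$ and $\epsilon>0$, for all large $q$ and all $z\in\mathcal Z$ the cap extends back to $s=s_0$. For $s_0\le s\le R$ it satisfies*
$$|L-s^{-1}\mathbf 1|\le Cs^{-3}+\epsilon s,\qquad |y-z-(\log s)\mathbf 1|\le Cs^{-2}+7\epsilon. \tag{3.9}$$

*Proof.* We may assume $\epsilon<\frac1{10}$. Put $E=L-s^{-1}\mathbf 1$ and $D=y-z-(\log s)\mathbf 1$.

As $q\to\infty$, the hatted solution converges to the cigar
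$$\hat y=z+\big(0,\log\tanh(\hat t/2),0\big),\qquad \hat L=(0,1/\sinh\hat t,0),\qquad\hat\xi=\coth\hat t .$$
The convergence is locally uniform in $\hat t>0$ and uniform in $z$. So at a fixed large value of $\hat t$, and for all large $q$, we have $s>R$, $|E|\le\epsilon s$ and $|D|\le\epsilon$.

From this point we follow the solution in the variable $\tau=T-t$:
$$s_\tau=-1-|L|^2,\qquad E_\tau=-sE-r-s^{-2}(1+|L|^2)\mathbf 1,\qquad D_\tau=-E+s^{-1}|L|^2\mathbf 1 .$$
Consider the region $s\ge4$, $|D|\le1$, $|E|\le s/4$. In it, $r=s^{-2}r(z+D)=O(s^{-2})$. Also $|L|^2\le2|E|^2+16s^{-2}$, so $1+|L|^2\le s^2/4$. It follows that
$$|E|_\tau\le-\tfrac34s|E|+C_1s^{-2},$$
with $C_1$ depending only on $p$ and $m$.

Let $\chi=\max(|E|-2C_1s^{-3},0)$. Since $s$ decreases, $\chi_\tau\le-\frac34s\chi$ almost everywhere. Hence
$$(\chi/s)_\tau\le-\tfrac34\chi+\chi s^{-2}(1+|L|^2)\le-\tfrac12\chi .$$
This gives $\chi\le\epsilon s$ and $\int\chi\,d\tau\le2\epsilon$.

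In the same region, $|D_\tau|\le3\chi+C_2s^{-3}$. Since $s_\tau\le-1$, integration gives $|D|\le7\epsilon+C_2s^{-2}$. If $s_*$ is large, these bounds keep the solution inside the region until $s=s_0$. $\square$

A *conical end* is a solution on $s_0\le s<\infty$ that satisfies (3.9) with $\epsilon=0$ for some $z\in\mathcal Z$. **Fix** $s_0\ge\max(s_*,4)$ so large that, along every conical end,
$$L_i>0,\qquad |L|<1,\qquad |U-\zeta(z)|_\infty\le\tfrac18,\qquad\text{and}\quad|r_1-r_3|\le|v|\ \text{ where }w=0. \tag{3.10}$$

From now on, the *data* of a solution are its values $(y,L)$ at $s=s_0$. Let $\mathcal A$ be the set of data of conical ends. Bounds of the form (3.9) pass to limits. So $\mathcal A$ is compact, and it contains every limit point of cap data as $q\to\infty$.

**Lemma 3.** *A conical end has the following properties at $s=s_0$.*

1. *$ww'\le0$.*
2. *If $w=0$, then $|v'|\le\frac12|v|$.*
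3. *If $v=w=0$, then $uu'\le0$.*

*Proof.* Since $1\le s'\le2$, we have $t\to\infty$ and $V=O(e^{-s^2/4})$. By (3.3), $Vww'$ is nondecreasing, and it tends to $0$. This proves (1). It also shows that $w(s_0)=0$ forces $w\equiv0$.

Suppose $w\equiv0$. Then $v''=sv'+r_1-r_3$. Wherever $|v'|>\frac12|v|$, we have $|v'|'\ge(s-2)|v'|\ge2|v'|$. So this inequality, once true, persists, and $|v'|$ grows. That contradicts $L\to0$, which proves (2).

If also $v(s_0)=0$, then $v\equiv0$ by (2). By (3.5), $Vh^{-2}(x-1)x'$ is nondecreasing, and it tends to $0$. This proves (3). $\square$

### 3.4 Cores

Let $\Gamma_\phi$ be the solution of type (O) with $f(0)=-\frac n2-\phi$. Then $\Gamma_0$ is the Gaussian solution $h=t$, $\xi=N/t-t$. **Fix** $\delta>0$ so small that, for $|\phi|\le\delta$, the solution $\Gamma_\phi$ reaches $s_0$ with $x>0$ and $|u|\le\frac18$ throughout.

By (3.7), $x=1+\phi t^2/(Nn)+O(t^4)$. So (3.5) gives
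$$\pm u>0\ \text{ and }\ \pm u'>0\quad\text{at }s_0\text{ on }\Gamma_{\pm\delta}. \tag{3.11}$$

The *core* with parameters $\beta=(\phi,\rho,w_0)$ is the solution of type (S) with
$$f(0)=-\tfrac n2-\phi,\qquad h(0)=\rho>0,\qquad w(0)=w_0 .$$
If $w_0\ne0$, then (3.3) shows that
$$w\text{ and }w'\text{ have the sign of }w_0\text{ for all }t>0. \tag{3.12}$$

If $w_0=0$, then $w\equiv0$ by uniqueness. In this case $(v,v')$ never vanishes, since otherwise $v\equiv0$, whereas $v\to-\infty$ as $t\to0$. Take the continuous argument of $v+iv'$ that lies in $(\pi/2,\pi)$ for small $t$. Let $\Theta(\phi,\rho)$ be its value at $s_0$. It is continuous in $(\phi,\rho)$.

**Lemma 4.** *Let $w_0=0$. As $\rho\to0$, the following hold uniformly for $|\phi|\le\delta$: the core reaches $s_0$, its data converge to those of $\Gamma_\phi$, and $\Theta\to-\infty$.*

*Proof.* **Step 1: the cone as a fixed point.** In the subsystem $w\equiv0$, where $\xi>0$, use the scale-invariant variables
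$$X=L/\xi,\qquad Y=r/\xi^2,\qquad W=\mu/\xi^2,\qquad d\sigma=\xi\,dt .$$
Let dots denote $\sigma$-derivatives. We obtain a five-dimensional system:
$$\dot X_i=-X_i+Y_i-W+X_i(|X|^2+W),$$
$$\dot Y_i=2Y_i(|X|^2+W-X_i),\qquad \dot W=2W(|X|^2+W).$$
The function $\mathcal H=\mathcal F/\xi^2=1-|X|^2-\operatorname{tr}Y+(N-1)W$ satisfies
$$\dot{\mathcal H}=2\mathcal H(|X|^2+W)+2W(\operatorname{tr}X-1).$$

The point $P$ given by $X_i=1/N$, $Y_i=(N-1)/N^2$, $W=0$ is fixed. Split the variations of $X$ and $Y$ into trace and trace-free parts. The eigenvalues at $P$ are then seen to be $\lambda/N$, where $\lambda$ runs through $2,\,2,\,-(N-1)$ and the roots of
$$\lambda^2+(N-1)\lambda+2(N-1)=0 .$$
So $P$ is hyperbolic, with a two-dimensional unstable manifold.

The differentials $dW$ and $d\mathcal H$ at $P$ are independent left eigenvectors with eigenvalue $2/N$. Hence $(W,\mathcal H)$ are local coordinates on the unstable manifold, and the linear part of the flow there is scalar. By Poincaré's linearization theorem, exactly one orbit leaves $P$ along each tangent ray. In particular, $\Gamma_\phi$ is the only orbit leaving $P$ with $W>0$ and $\mathcal H/W\to-n-2\phi$.

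**Step 2: the Ricci-flat limit.** Rescale lengths in the core by $1/\rho$. Then $\mu=\rho^2$ and $\mathcal F(0)=O(\rho^2)$. By Lemma 1, the rescaled cores converge, uniformly in $\phi$, to the solution with $\mu=0$ and $\mathcal F(0)=0$. This is Böhm's Ricci-flat solution.

By (3.2) it has $\mathcal F\equiv0$ and $f'\equiv0$. Its orbit therefore lies in the compact set where $W=\mathcal H=0$, $\operatorname{tr}X=1$ and $Y_i\ge0$. Along it,
$$\frac d{d\sigma}\sum d_i\log Y_i=2(N|X|^2-1)\ge0,$$
with equality only if $X=\mathbf 1/N$. On its $\omega$-limit set we thus have $Y_i>0$ and $X\equiv\mathbf 1/N$. The equation for $\dot X$ shows that this set is $\{P\}$.

Along this orbit, $Y_1=Y_3e^{-2v}$. So $v$ solves $\ddot v+a\dot v+bv=0$, where
$$a=1-|X|^2\to\frac{N-1}N,\qquad b=Y_3\,\frac{1-e^{-2v}}v\to\frac{2(N-1)}{N^2}.$$
Because $N\le8$, the limits satisfy $a^2<4b$. Hence $v$ has infinitely many zeros, all simple.

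It follows that the number of zeros of $v$ on the core, in the region $\xi>0$, tends to infinity as $\rho\to0$. At every zero of $v$, the argument of $v+iv'$ has $t$-derivative $-1$. So it crosses the levels $\frac\pi2+\pi\mathbb Z$ only downwards. This gives $\Theta\to-\infty$, once we know that the core reaches $s_0$.

**Step 3: leaving $P$.** Let $\rho_\nu\to0$ and $\phi_\nu\to\phi$. By Step 2, there are times $t_\nu\to0$ at which the cores converge to $P$.

Fix a small closed ball about $P$ on which $|X|^2\ge1/(2N)$. Since $\dot W\ge W/N>0$ there, each core leaves the ball, after a $\sigma$-time that tends to infinity. A subsequence of the first exit points converges to a point $P_*\ne P$. The backward orbit of $P_*$ stays in the ball, so $P_*$ lies on the local unstable manifold.

While $\xi>0$, the quantity $f'^2+2f^2$ is nonincreasing by (3.2). Hence $|f-f(0)|\le Ct$. In the ball, $(\sqrt W)'\ge1/(2N)$, so $t\le t_\nu+2N\sqrt W$. Since $\mathcal H=2fW$, passing to the limit gives
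$$|\mathcal H+(n+2\phi)W|\le CW^{3/2}$$
on the backward orbit of $P_*$.

As $(W,\mathcal H)\ne(0,0)$ on this orbit, we conclude that $W>0$ and $\mathcal H/W\to-n-2\phi$. By Step 1, $P_*$ lies on $\Gamma_\phi$. Near $P_*$, the variables $(X,Y,W)$ determine $(y,L,\xi)$. Continuous dependence on initial values finishes the proof. $\square$

### 3.5 Matching

For core parameters $\beta$, write $U(\beta)$ and $U'(\beta)$ for the values at $s_0$. Put $\varrho(\beta)=|v(\beta)+iv'(\beta)|$. Say that data $\alpha$ are *paired* with $\beta$ if $U(\alpha)=U(\beta)$.

First take $w_0=0$. Choose $\rho_1$ so small that, for $\rho\le\rho_1$, the cores reach $s_0$ with $|U|_\infty<\frac14$, and
$$\pm\big(u'(\beta)-u'(\alpha)\big)>0\quad\text{whenever }\phi=\pm\delta\text{ and }\alpha\in\mathcal A\text{ is paired with }\beta. \tag{3.13}$$
Such a choice exists. Otherwise Lemma 4 and the compactness of $\mathcal A$ give a conical end with $v=w=0$, $u=u(\Gamma_{\pm\delta})$ and $\pm u'\ge\pm u'(\Gamma_{\pm\delta})$. This contradicts (3.11) and Lemma 3(3).

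Choose an integer $J$ with $\Theta+2\pi J>\frac\pi2$ at $\rho=\rho_1$ for all $|\phi|\le\delta$. By Lemma 4, choose $\rho_2<\rho_1$ with $\Theta+2\pi J<-\frac\pi2$ at $\rho=\rho_2$ for all $|\phi|\le\delta$. Let
$$Q=[-\delta,\delta]\times[\rho_2,\rho_1]\times[-\delta',\delta'] .$$
For small $\delta'>0$, all cores with $\beta\in Q$ reach $s_0$ with $|U|_\infty<\frac14$ and $\varrho>0$. The argument $\Theta$ extends continuously to $Q$, and the two inequalities on the $\rho$-faces persist.

Let $\tilde\Theta$ be $\Theta+2\pi J$ truncated to $[-\frac\pi2,\frac\pi2]$. Define
$$G(\beta,\alpha)=\big(u'(\beta)-u'(\alpha),\ \ \varrho(\beta)\sin\tilde\Theta(\beta)-v'(\alpha),\ \ w'(\beta)-w'(\alpha)\big).$$

**Claim.** *If $\delta'$ is small, the following hold whenever $\alpha\in\mathcal A$ is paired with $\beta\in Q$.*

- *(a) $|v'(\alpha)|<\varrho(\beta)$.*
- *(b) $G_i>0$ on the upper $i$th face of $Q$, and $G_i<0$ on the lower one, for $i=1,2,3$.*

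For $w_0=0$, statement (a) follows from Lemma 3(2), and (b) for $i=1$ is (3.13). By compactness, both persist for small $|w_0|$. Statement (b) for $i=2$ follows from (a), since $\sin\tilde\Theta=\pm1$ on those faces. For $i=3$ it follows from (3.12) and Lemma 3(1). This proves the Claim.

Fix such a $\delta'$. Let $\alpha_q(z)$ be the data of the cap; they are continuous in $z$. For all large $q$, (a) and (b) also hold whenever $\alpha_q(z)$ is paired with $\beta$. Indeed, a sequence of violations with $q\to\infty$ would subconverge to a violation with $\alpha\in\mathcal A$. By Lemma 2 and (3.10), we also have $|U(\alpha_q(z))-\zeta(z)|_\infty\le\frac14$ for large $q$.

Consider the continuous map
$$\mathcal Z\times Q\to\mathbb R^6,\qquad(z,\beta)\mapsto\Big(U(\alpha_q(z))-U(\beta),\ G(\beta,\alpha_q(z))\Big).$$
Its first component is within $\frac12$ of $\zeta(z)$ in the maximum norm. So it does not vanish when $z\in\partial\mathcal Z$.

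Deform the second component linearly to $\beta-\beta_c$, where $\beta_c$ is the centre of $Q$. By (b), no zero occurs on the boundary during this deformation. Then deform the first component linearly to $\zeta(z)$. Again no zero occurs on the boundary. The final map is an affine isomorphism with an interior zero. Hence the original map has degree $\pm1$, and it has a zero.

At this zero, (a) gives $|\sin\tilde\Theta|<1$. So the truncation is inactive, and $\varrho\sin\tilde\Theta=v'(\beta)$. The core and the cap thus have the same $(U,U')$ at $s_0$. By (3.6) they have the same data. For a suitable $T$ they form a single solution of (3.1), which defines a smooth shrinker on $M_q$.

### 3.6 Geometry of the solutions

For large $q$, all $L_i$ are positive at $s_0$. There $f'=\operatorname{tr}L+s_0>0$, so $f$ is nonconstant.

The manifold $M_q$ is an $S^{p+2}$-bundle over the simply connected manifold $B$. So it is simply connected, and $H^2(M_q)$ is pulled back from $B$. No degree-two class has nonzero top power, so $M_q$ admits no Kähler metric.

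The isotropy group $SO(p)$ acts irreducibly on $TS^p$ and trivially on its complement. So $TS^p$ lies in one de Rham distribution $E$. At $s_0$, a unit field $e$ tangent to $S^p$ has $\nabla_ee\equiv-L_1\partial_t$ modulo $TS^p$. Hence $\partial_t\in E$ along this slice. Then $E$ contains the image of the shape operator of the slice, which is invertible. Thus $E=TM_q$, and the shrinker is nonstandard.

Fix any $s_1>s_0$. For large $q$, Lemma 2 and (3.10) give $s'\le2$ on $[s_0,s_1]$. So
$$\operatorname{diam}M_q\ge T\ge(s_1-s_0)/2,$$
and the diameter tends to infinity. Finally, (3.7) applied to the hatted solution gives $f''(T)=-R^2/2+O(1)$. So at $t=T$,
$$\operatorname{scal}=n-\Delta f=n-2f''(T)=R^2+O(1)\to\infty .$$
This proves Theorem B. $\square$

## 4. Proofs of the Main Theorem and the Corollary

**Main Theorem.** For $6\le n\le9$, apply Theorem B with $B=\mathbb{CP}^1$, $\mathcal L=\mathcal O(1)$, $p=n-4$ and $q$ even. The real vector bundle $\mathbb R^{p+1}\oplus\mathcal L^q$ is then trivial, so $M_q\cong S^2\times S^{n-2}$. The diameters tend to infinity, so infinitely many of these shrinkers are distinct.

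For $n\ge10$, apply Theorem A with $p=1$ and $q$ even. Take $r=1$ if $n$ is odd and $r=2$ if $n$ is even. Projection to the first $S^3/S^1$ makes $M_{1,q}$ a bundle over $S^2$ with fibre $S^{2\ell+1}\times(S^3)^{r-1}$. Its clutching loop in $SO(2\ell+2)\times SO(4)^{r-1}$ has even total weight in each factor, so it is null-homotopic. Hence
$$M_{1,q}\cong S^2\times S^{2\ell+1}\times(S^3)^{r-1}.$$
The volumes tend to zero, so again infinitely many are distinct. $\square$

**Corollary.** (1) For $n\le9$ this is Theorem B. For larger $n$, take products with a round sphere.

(2) For $n=7$ and $n\ge9$, vary $p$ in Theorem A. By (2.6) this gives infinitely many homotopy types. For $n=8$, use Theorem B with $B=\mathbb{CP}^2$ and $\mathcal L=\mathcal O(1)$. The first Pontryagin class of $M_q$ is $(3+q^2)a^2$, where $a$ generates $H^2(M_q;\mathbb Z)$. The class $a^2$ has infinite order, because the bundle has a section. So different $q$ give different manifolds.

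(3) Let $B$ range over the smooth cubic surfaces, with $\mathcal L=K_B$ and $p\in\{2,3\}$. These surfaces are Kähler–Einstein [Ti]. They have no holomorphic vector fields, so their metrics vary smoothly in local families.

The equations and boundary conditions of Section 3 do not depend on the choice of $B$. Fixing one large $q$ and one solution therefore gives a smooth family of nonstandard shrinkers.

The set $\{t=T\}$ is the only component of codimension two of the critical set of $f$. It is a Riemannian product of a round $S^p$ and a rescaled copy of $B$. So the shrinker determines $B$ up to homothety, and hence up to biholomorphism or conjugation. Cubic surfaces have four complex moduli, which proves the claim. $\square$
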